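# Toroidal rational homology spheres have framed instanton homology of dimension at least five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Baldwin and Sivek that $\dim I^\sharp(Y)\ge 5$ for every toroidal rational homology sphere $Y$. It follows that toroidal integer homology spheres have nonzero instanton Floer homology, and that toroidal 3-manifolds with $|H_1|\le4$ have irreducible $SU(2)$ representations.

## 1. Introduction

All Floer groups have complex coefficients. A closed oriented 3-manifold is *toroidal* if it contains an embedded incompressible torus. Our main result is Conjecture 1.4 of Baldwin and Sivek [BS1].

**Theorem 1.** *If $Y$ is a toroidal rational homology 3-sphere, then $\dim I^\sharp(Y)\ge5$.*

**Corollary 2.**

1. *If $Y$ is toroidal and $|H_1(Y;\mathbb Z)|\le 4$, then $\pi_1(Y)$ has an irreducible $SU(2)$ representation.*
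2. *Floer's instanton homology $I_*(Y)$ is nonzero for every toroidal integer homology sphere. Hence an irreducible integer homology sphere with $I_*(Y)=0$ is $S^3$ or hyperbolic.*

Part 1 is Conjecture 1.5 of [BS1]. As observed there, it follows from Theorem 1 and [BS2, Corollary 4.10]. Part 2 follows from Theorem 1 and [Sc, Theorem 1.3], together with geometrization and the Seifert fibered case [FS].

**Previous results.** Baldwin and Sivek proved Theorem 1 for splices of nontrivial knots in integer homology spheres that are instanton L-spaces [BS1]. Li and Ye computed $I^\sharp$ for splices with twist knots [LY5]. Corollary 2(1) was proved for $H_1=0$ by Lidman, Pinzón-Caicedo and Zentner [LPZ]. Ghosh, Sivek and Zentner proved its $SL(2,\mathbb C)$ analogue, constructing $SU(2)$ representations in a number of cases along the way [GSZ1, GSZ2]. The Heegaard Floer analogue of Theorem 1 is due to Hanselman, Rasmussen and Watson [HRW], after work of Hedden–Levine and Eftekhary. It rests on the pairing theorem of bordered Floer homology. Our proof uses no pairing theorem.

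**Method.** Li and Ye [LY1] determine the instanton dimensions of surgeries on knots in $S^3$ by keeping track of the bundles in all surgery triangles at once, and using the relations that come from embedded spheres of square $-1$ and $-2$. We apply their idea to an arbitrary *knot manifold*: a compact, connected, oriented, irreducible 3-manifold $M$ with torus boundary and $b_1=1$, other than a solid torus. Write $\lambda$ for its rational longitude, $M(r)$ for a Dehn filling, and $K_r\subset M(r)$ for the core of the filling.

**Theorem 3.** *For every knot manifold $M$ there are finitely many slopes $v$, called corners, and positive integers $m(v)$, such that the seminorm*
$$\|y\|=\sum_v m(v)\,|v\cdot y|,\qquad y\in H_1(\partial M;\mathbb R),$$
*satisfies $\dim I^\sharp(M(r))=\|r\|$ for all slopes $r\ne\lambda$.*

We then show that singular instanton homology detects the corners. This gives a gluing inequality.

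**Theorem 4.** *Let $Y=M_1\cup M_2$ be a rational homology sphere obtained by gluing two knot manifolds. If $v\neq\lambda_1$ is a corner of $M_1$, then*
$$\dim I^\sharp(Y)\ \ge\ \dim KHI(M_2(v),K_v).$$

Surgery along a curve in the torus is taken from [BS1], and the use of Bhat's triangle for dual knots follows [Ye]. The final case division was guided by the immersed curves of [HRW]. The quoted results include some from the preprints [LY1], [Bh] and [BLY].

## 2. Notation and quoted results

Let $M$ be a knot manifold. Put $\Delta(a,b)=|a\cdot b|$, and call two slopes *adjacent* if $\Delta=1$. Let $o$ be the order of $\lambda$ in $H_1(M)$, and put $\kappa=o\,|\mathrm{Tors}\,H_1(M)|$. Then $o^2\mid\kappa$ and
$$|H_1(M(r))|=\kappa\,\Delta(r,\lambda),\qquad |H_1(M_1\cup M_2)|=\kappa_1\kappa_2\,\Delta(\lambda_1,\lambda_2),$$
where an infinite group is given order $0$. Put $q(r)=o\,\Delta(r,\lambda)$. Let $F$ be a minimal genus rational Seifert surface, with $o$ boundary components, and put $\theta=-\chi(F)$. Then $\theta\ge0$ and $\theta\equiv o \pmod 2$.

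A triple of slopes $(a,b,c)$ is a *triad* if $b$ is a framing of $K_a$ and $c$ is that framing plus one. This condition is invariant under cyclic permutation. Given a slope $r$, list the adjacent slopes as $r_n=r_0+nr$, so that each $(r,r_n,r_{n+1})$ is a triad.

**(A) Basic properties** [KM1, KM2, Sc, LY3]. The groups $I^\sharp(Z,\omega)$ and $KHI(Z,K)\cong I^\natural(Z,K)$ have Euler characteristic $\pm|H_1(Z)|$. All dimensions are unchanged by orientation reversal. The dimension of $KHI$ is multiplicative under connected sum of knots. Excision gives a Künneth isomorphism
$$I^\sharp(Z_1\#Z_2,L_1\sqcup L_2)\cong I^\sharp(Z_1,L_1)\otimes I^\sharp(Z_2,L_2)$$
for possibly empty links and arbitrary bundles. It is natural for split cobordisms.

**(B) Surgery relations.** Put $I_0(r)=I^\sharp(M(r))$, and let $I_1(r)$ be the framed instanton homology of $M(r)$ with $w_2$ dual to $K_r$. For adjacent $a,b$, the 2-handle cobordism $M(a)\to M(b)$ induces maps
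$$F^{ij}_{ab}:I_i(a)\to I_j(b),\qquad i,j\in\mathbb Z/2.$$
The bundle is dual to $i$ times the core plus $j$ times the cocore. For a triad $(a,b,c)$ the following hold.

- **(B1)** If $i+j+k$ is odd, then $F^{ij}_{ab},F^{jk}_{bc},F^{ki}_{ca}$ form an exact triangle ([Sc]; [LY1, Proposition 3.4]).
- **(B2)** If $i+j+k$ is even, then $F^{jk}_{bc}F^{ij}_{ab}=\pm F^{ik}_{ac}$ [LY1, Lemma 4.3].
- **(B3)** The two composites $I_i(r_{n-1})\to I_j(r_n)\to I_{i+1}(r_{n+1})$, for $j=0,1$, agree up to sign [LY1, Lemma 4.1(4)].

The last two are the relations for spheres of square $-1$ and $-2$. These spheres and the bundle surfaces lie outside $M\times[0,1]$, so the relations hold for every $M$.

**(C) Adjunction** [BS3, Theorem 1.16]. A cobordism with $b_1=0$ induces zero on $I^\sharp$, for every bundle, if it contains a closed connected oriented surface $\Sigma$ with $\Sigma\cdot\Sigma>\max(0,-\chi(\Sigma))$.

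**(D) The basepoint operator.** On unlinks and standard cobordisms between them, $I^\sharp$ is given by the Frobenius algebra $A=\mathbb C[X]/(X^2)$ [KM2, §8]. Merging a split unknot into a knot $K$ makes $I^\sharp(Z,K)$ an $A$-module. Put
$$u(K)=\dim I^\sharp(Z,K),\qquad s(K)=\dim KHI(Z,K),\qquad h(K)=\operatorname{rank}X .$$
Xie's earring triangle [Xie, §3] has two vertices $I^\sharp(Z,K)$, joined by a nonzero multiple of $X$. The third vertex is $I^\sharp$ of $K$ with an earring, which has dimension $2s(K)$ by excision. Hence
$$u=s+h,\qquad 0\le h\le s. \tag{1}$$
The last inequality uses $X^2=0$.

Xie works in $S^3$, but his triangle is an instance of the skein triangle of [KM2], which holds in any $Z$. The relevant cobordism is supported in a ball meeting $K$ in an arc. By (A), it acts by an element of $A$ that does not depend on $(Z,K)$.

We write $u(r),s(r),h(r)$ for these invariants of $K_r\subset M(r)$.

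**(E) Triangles involving knots.** Bhat [Bh, Theorem 1.1] gives an exact triangle with vertices $I_0(r_{n-1})$, $I_0(r_{n+1})$ and $I^\sharp(M(r),K_r)$.

Let $\gamma_n$ be a curve of slope $r_n$ on a torus around $K_r$, framed by that torus. Zero surgery on $\gamma_n$ turns $K_r$ into an unknot in $M(r_n)$. Surgery with coefficient $+1$ replaces the inner solid torus by one with meridian $r_{n+1}$. The proof of Floer's triangle is local to the surgery curve and is unaffected by a singular knot elsewhere. So there is an exact triangle
$$I^\sharp(M(r),K_r)\xrightarrow{\Phi_n} I_1(r_n)\otimes A\longrightarrow I^\sharp(M(r_{n+1}),K_{r_{n+1}})\longrightarrow I^\sharp(M(r),K_r), \tag{2}$$
whose maps commute with $X$ up to sign. The version for $KHI$ [BLY, Proposition 2.1] gives
$$|s(a+b)-s(b)|\le\dim I_0(a)\quad\text{for adjacent } a,b. \tag{3}$$

**(F) Gradings and bypasses** ([LY2]; [LY4, Lemmas 2.5, 2.6, 2.12]). Let $\Gamma_r$ be the sutured instanton homology of $-M$ with two sutures of slope $r$, so that $\dim\Gamma_r=s(r)$. The surface $F$ gives a grading $\Gamma_r=\bigoplus_i\Gamma_r(i)$, with
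$$i\in \tfrac12(q(r)+\theta)+\mathbb Z,\qquad |i|\le\tfrac12(q(r)+\theta),\qquad \dim\Gamma_r(i)=\dim\Gamma_r(-i).$$

Let $r\ne\lambda$ and $q=q(r)$. After reversing the indexing of the $r_n$ if necessary, there are two exact triangles
$$\Gamma_{r_n}(i\pm \tfrac q2)\to\Gamma_{r_{n+1}}(i)\to\Gamma_r(i\mp \tfrac{q_n}2)\to\Gamma_{r_n}(i\pm\tfrac q2). \tag{4}$$
Here $q_n=q_0+nq$ and $|q_n|=q(r_n)$. The composite $\partial_\pm:\Gamma_r\to\Gamma_{r_n}\to\Gamma_r$ of two maps of the same sign has degree $\pm q$. Up to a nonzero scalar it is independent of $n$.

Let $t$ be the dimension of the sutured instanton homology of $M$ cut along $F$. Then $t\ge1$, with equality only if $F$ is a fiber [KM1, GL]. The extreme summands of $\Gamma_r$ are computed by sutured decomposition along $F$. They have dimension $t$ if $r\neq\lambda$, so in that case $s(r)\ge2$.

If $r=\lambda$, the extreme summands have dimension $2t$. Indeed, the decomposition then has one suture tripled. A product annulus splits off a solid torus with four longitudinal sutures, whose homology has dimension two.

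**(G) The Bhat–Li–Ye formula** [BLY, Theorem 1.4]. There are nonzero scalars $c_\pm$ with
$$u(r)=2s(r)-2\operatorname{rank}(c_+\partial_++c_-\partial_-).$$
For a null-homologous fibered knot of positive genus in a rational homology sphere, this rank is positive ([BLY, §1.1], based on [BS4]).

**(H) Torsion** [LY3, FJR]. The number $s(r)$ is at least the sum of the absolute values of the coefficients of $(1-[r])\tau(M)\in\mathbb Z[H_1(M)]$, where $\tau(M)$ is the Turaev torsion.

## 3. The filling seminorm

**Lemma 3.1.** *Let $a,b$ be adjacent, with $a\cdot\lambda>0$, $b\cdot\lambda>0$ and $q(a)+q(b)>\theta$. If $i+j+k$ is odd, then*
$$\dim I_k(a+b)=\dim I_i(a)+\dim I_j(b).$$

*Proof.* Name the slopes so that $(a,b,a+b)$ is a triad. The cobordism $M(a)\to M(b)$ is positive definite and has $b_1=0$. It is the union of $M\times[0,1]$ and a 4-ball, on whose boundary $\partial F$ is a $(q(a),q(b))$ torus link. Cap off $F$ with the fiber surface of this link. The resulting surface satisfies
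$$\Sigma\cdot\Sigma=q(a)q(b),\qquad -\chi(\Sigma)=\theta+q(a)q(b)-q(a)-q(b).$$
So $F_{ab}^{ij}=0$ by (C), and (B1) gives the result. ∎

Every slope $r\ne\lambda$ occurs as such an $a$. Comparing the four equations gives
$$\dim I_0(r)=\dim I_1(r)=:d(r)\qquad(r\ne\lambda). \tag{5}$$
Extend $d$ homogeneously to rational classes off the line of $\lambda$. By repeated Farey subdivision, $d$ is linear on the cone spanned by any pair $a,b$ as in Lemma 3.1.

Now fix any slope $r$, possibly $\lambda$, and put $\mathbf I_n=I_0(r_n)\oplus I_1(r_n)$. Define $T,S:\mathbf I_n\to\mathbf I_{n+1}$ by
$$T=F^{00}\oplus F^{11},\qquad S=F^{01}\oplus F^{10}.$$
Thus $T$ preserves the two labels and $S$ exchanges them.

**Lemma 3.2.** *The difference $d(r_{n+1})-d(r_n)$ equals a constant $\alpha$ for $n\gg0$. For $N\gg0$,*
$$d(r_N)+d(r_{-N})-2N\alpha\ \ge\ \operatorname{rank}\big(T^{2N}:\mathbf I_{-N}\to\mathbf I_N\big).$$

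*Proof.* Put $L_n=\ker T\subset\mathbf I_n$. By (B1), $L_n$ is the direct sum of the images of $I_1(r)$ in the two summands. By (B2), $S(L_n)=L_{n+1}$. So $l_n=\dim L_n$ is nonincreasing, with an eventual value $l$. Put $\alpha=\dim I_1(r)-l$. Exactness gives
$$\tfrac12\dim\mathbf I_{n+1}-\tfrac12\dim\mathbf I_n=\alpha-(l_n-l). \tag{6}$$

Let $Q_n\subset\mathbf I_n$ consist of the elements killed by a power of $S$. Then $\dim(L_n\cap Q_n)=l_n-l$. We claim that $T(Q_{n-1})=Q_n$.

By (B3), $S$ and $T$ commute up to sign on each summand, so $T(Q_{n-1})\subset Q_n$. Conversely, let $x$ lie in one summand of $\mathbf I_n$, with $S^kx=0$. By (B2), the map from that summand to $I_1(r)$ factors through $S^k$, so it kills $x$. By (B1), $x=Ty$ for some $y$ in one summand. Then $TS^ky=0$, so
$$S^ky\in L_{n-1+k}=S^k(L_{n-1}).$$
After subtracting an element of $L_{n-1}$ from $y$, we have $y\in Q_{n-1}$ and still $Ty=x$. This proves the claim.

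The claim implies
$$\sum_{n=-N}^{N-1}(l_n-l)\le\dim\ker T^{2N}=2d(r_{-N})-\operatorname{rank}T^{2N}.$$
Summing (6) over the same range finishes the proof. ∎

*Proof of Theorem 3.* Choose $\mu$ adjacent to $\lambda$, and consider $\phi(\xi)=d(\mu+\xi\lambda)$. Each unit interval is covered by finitely many cones as in Lemma 3.1. So $\phi$ extends to a continuous piecewise linear function on $\mathbb R$ with integer slopes.

For $r\neq\lambda$, Lemma 3.1 gives $\alpha=d(r)$. The vectors $r_N$ and $-r_{-N}$ approach the direction of $r$ from opposite sides, and their sum is $2Nr$. So Lemma 3.2 says that $\phi$ is convex at $r$. Hence $\phi$ is convex.

Now take $r=\lambda$. Applying Lemma 3.2 to $M$ and to $-M$ shows that $d(r_{\pm N})$ has an eventual growth rate $\alpha_\pm$. The inequality in the lemma gives $\alpha_-\ge\alpha_+$ for $M$, and the reverse for $-M$. So $\alpha_+=\alpha_-=\alpha$, and $\phi$ has finitely many breakpoints.

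Setting $\|\lambda\|=\alpha$ extends $d$ to a continuous, even, piecewise linear function $\|\cdot\|$ on the plane. By Lemma 3.2 it is also convex across $\lambda$.

Its linear pieces are integral. They are congruent modulo 2, because $d(r)\equiv\kappa\, r\cdot\lambda$ by (A). So across a slope $v$ the function changes by $2m(v)\,|v\cdot y|$, for an integer $m(v)\ge0$. The difference $\|y\|-\sum m(v)|v\cdot y|$ is then linear and even, hence zero. ∎

Put $m(r)=0$ if $r$ is not a corner. For every slope $r$ and all $N\gg0$,
$$\|r_{\pm(N+1)}\|=\|r_{\pm N}\|+\|r\|,\qquad \|r_N\|+\|r_{-N}\|=2N\|r\|+2m(r). \tag{7}$$

## 4. Dual knots and corners

Bhat's triangle and (7) give $u(r)\ge2\|r\|$ for every $r$. With (1), this reads
$$2\|r\|\le u(r)=s(r)+h(r)\le 2s(r). \tag{8}$$
So the *excess* $e(r)=s(r)-\|r\|$ is nonnegative. It is even by (A). Call a slope $r\ne\lambda$ *simple* if $e(r)=0$. A *gap* is a component of the circle of real slopes with $\lambda$ and the corners removed.

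**Proposition 4.1.** *Let $r\ne\lambda$.*

- **(a)** *The slope $r$ is a corner if and only if $u(r)>2\|r\|$. In that case $u(r)\ge2\|r\|+2$ and $e(r)\ge2$.*
- **(b)** *The excess is constant on each gap.*
- **(c)** *At most one gap has excess zero. On this "simple gap", $\|\cdot\|=k\,\Delta(\cdot,\lambda)$ for a constant $k$.*
- **(d)** *If $r$ is a corner with $e(r)=2$ and $u(r)<2s(r)$, then a simple gap exists and $r$ is one of its endpoints.*
- **(e)** *If $e(r)>0$ and $s(r)\le4$, then $r$ is a corner.*

*Proof.* For $n\gg0$, Bhat's triangle gives
$$u(r_{n+1})\le\|r_n\|+\|r_{n+2}\|=2\|r_{n+1}\|,$$
and equality holds by (8). So (2) gives
$$u(r)-2\|r\|=2\operatorname{rank}\Phi_n\qquad(n\gg0). \tag{9}$$

*Step 1: if $r$ is not a corner, then $u(r)=2\|r\|$.*

By Lemma 3.2 and (7), $T^{2N}=0$ for large $N$. Place $\gamma_{-N},\dots,\gamma_{N+1}$ on concentric tori around $K_r$, with $\gamma_{-N}$ innermost. Attach 2-handles along all these curves, and use the bundle dual to the cocore of the outermost handle. We compute the induced map on $I^\sharp(M(r),K_r)$ in two ways.

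First attach the handles from the inside out. The first makes $K_r$ a split unknot in $M(r_{-N})$. The next $2N$ induce $T^{2N}\otimes1$ on $I_0(r_{-N})\otimes A$. So the total map is zero.

Now attach them from the outside in. The first induces $\Phi_{N+1}$. When we reach $\gamma_j$, for $j\le N$, its torus lies in an $S^3$ summand. There it bounds, on the outside, a solid torus with meridian $r_{j+1}$. Hence $+1$ surgery on $\gamma_j$ would produce a summand $S^1\times S^2$ in which the knot is $S^1\times\{\mathrm{pt}\}$. Such a pair has no flat singular connections, for any bundle. By Floer's triangle, the handle along $\gamma_j$ induces an isomorphism.

Thus $\Phi_{N+1}=0$, and (9) applies.

*Step 2: if $u(r)=2\|r\|$, then $e(r_n)=e(r)$ for $|n|\gg0$.*

For $n\gg0$, (9) shows that (2) is a short exact sequence with submodule $I_1(r_n)\otimes A$. Free $A$-modules are injective, so the sequence splits and
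$$h(r_{n+1})=h(r)+\|r_n\|.$$
At both $r$ and $r_{n+1}$ we have $u=2\|\cdot\|$, and therefore $e=\|\cdot\|-h$. So $e(r_{n+1})=e(r)$. For $n\ll0$, reverse the orientation of $M$.

*Step 3: proof of (b).*

Let $a,b$ be adjacent and span a cone inside a gap. By (3), $e(b+Na)\le e(b)$. By Steps 1 and 2, $e(b+Na)=e(a)$ for large $N$. By symmetry, $e(a)=e(b)$. Any two rational slopes in a gap are joined by a chain of such cones.

*Step 4: first moments.*

Write $V=\Gamma_r$, $e=e(r)$ and $s_n=s(r_n)$, indexed as in (4). Let $e_\pm$ be the value of $e(r_n)$ for $\pm n\gg0$. For a graded space $W$, put $\mathfrak m(W)=\sum_i i\dim W(i)$. This vanishes on every $\Gamma_a$, by symmetry.

Let $P_n\subset V$ be the image of $\Gamma_{r_{n+1}}$ in the positive triangle (4). The sequence
$$0\to V/P_n\to\Gamma_{r_n}\to\Gamma_{r_{n+1}}\to P_n\to0$$
is exact. Taking dimensions and first moments, with the shifts in (4), gives
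$$2\dim P_n=s(r)+s_{n+1}-s_n,\qquad 4\,\mathfrak m(P_n)=q_{n+1}s_n-q_ns_{n+1}.$$
For $\pm n\gg0$ we have $s_{n+1}-s_n=\pm\|r\|$. So for large $N$,
$$\dim V/P_N=\dim P_{-N}=\tfrac e2,\qquad 4\,\mathfrak m(P_{\pm N})=q\,s_{\pm N}\mp q_{\pm N}\|r\|. \tag{10}$$

The map $\partial_+$ kills $P_N$ and has image in $P_{-N}$, so its rank is at most $e/2$. Suppose equality holds. Then $\partial_+$ induces an isomorphism $V/P_N\to P_{-N}$ of degree $q$, and so
$$\mathfrak m(P_N)+\mathfrak m(P_{-N})=qe/2.$$
By (10) and (7), this says
$$2m(r)+e_++e_-=2e. \tag{11}$$
The same argument, with gradings negated, applies to $\partial_-$. Thus both $\partial_\pm$ have rank at most $e/2$, and (11) holds if either has rank $e/2$.

*Step 5: the remaining assertions.*

(a) Suppose $u(r)=2\|r\|$. By (G), $c_+\partial_++c_-\partial_-$ has rank $e$, so (11) holds. By Step 2, $e_\pm=e$. Hence $m(r)=0$. The converse is Step 1. The final assertions follow from (8), since $u$ and $e$ are even.

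(c) If $e=0$, then $r$ lies in a gap by (a), and $P_N=V$. So (10) gives $q\|r_N\|=q_N\|r\|$. The seminorm is therefore proportional to $\Delta(\cdot,\lambda)$ on this gap, that is, $\phi$ is constant there. A convex function is constant on at most one maximal interval of linearity.

(d) By (G), one of $\partial_\pm$ has rank $1=e/2$. So (11) gives $e_++e_-\le2$, and one of $e_\pm$ is zero.

(e) The pair $(\|r\|,s(r))$ is $(1,3)$ or $(2,4)$. In the first case $u(r)\ge3$, and (a) applies.

In the second case $|H_1(M(r))|=2$, so $o=1$. Suppose $r$ is not a corner. The inequality $\|\cdot\|\ge\kappa\Delta(\cdot,\lambda)$ is an equality at $r$, and both sides are linear near $r$. So it is an equality near $r$, and $q\|r_N\|=q_N\|r\|$. By (b), $s_N=\|r_N\|+2$. Now (10) gives $\mathfrak m(P_N)=q/2$, so the one-dimensional space $V/P_N$ lies in grading $-q/2$. But $\theta$ is odd, so all gradings lie in $\frac{q+1}2+\mathbb Z$. This is a contradiction. ∎

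## 5. The gluing inequality

**Lemma 5.1.** *For knots $K_i\subset Z_i$, we have $h(K_1\#K_2)\ge h(K_1)h(K_2)$.*

*Proof.* Let $\beta$ be the band map from $K_1\sqcup K_2$ to $K_1\#K_2$, and let $\beta'$ be its reverse. The composite cobordism is the product with a tube joining the two components. It is obtained by merging the two ends of a standard annulus into $K_1$ and $K_2$. The annulus has invariant $X\otimes1+1\otimes X$. So, up to signs, $\beta'\beta=X_1+X_2$, where $X_i$ acts on the $i$-th tensor factor.

Since $X\beta=\pm\beta X_1$ and $X_1^2=0$, we get $\beta'X\beta=\pm X_1X_2$. This map has rank $h(K_1)h(K_2)$. ∎

Let $Y=M_1\cup M_2$ be as in Theorem 4, and put $D=\dim I^\sharp(Y)$. From now on, the subscripts on $\lambda_i,s_i,h_i,e_i,\|\cdot\|_i$ and so on refer to $M_i$.

Fix a slope $r$ on the common torus. Let $E$ be the exterior in $Y$ of a curve of slope $r$ on that torus, and let $f$ be its surface framing. Then $E$ is a knot manifold, and
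$$E(f)=M_1(r)\#M_2(r).$$
The core $K_f$ is the connected sum of the two cores. The fillings of $E$ adjacent to $f$ are obtained from $Y$ by changing the gluing by Dehn twists along $r$. Let $Y_\pm$ be the two obtained by a single twist.

**Lemma 5.2.** *We have $\|f\|_E\le\|r\|_1\|r\|_2$, with equality if $r\ne\lambda_1,\lambda_2$.*

*Proof.* The equality is the Künneth formula. Suppose $r=\lambda_1$, so that $r\ne\lambda_2$.

For any knot manifold and slope $r$, let $\rho(n)$ be the rank of $F^{00}_{r,r_n}$. By (B1) and (7),
$$\dim I_0(r)-2\rho(n)=\pm\|r\|\qquad(\pm n\gg0).$$
So we may fix $n_2\ll0$ with $\rho_2(n_2)=\|r\|_2$.

Attach 2-handles to the two cores with framings $n_1,n_2$, and slide one over the other, as in [BS5, Lemma 5.2]. This shows that the tensor product of the two surgery maps factors through the surgery map of $K_f$ with framing $n_1+n_2$. Hence $\rho_E(n_1+n_2)\ge\rho_1(n_1)\|r\|_2$. For $n_1\gg0$ we obtain
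$$\|f\|_E\le\big(\dim I^\sharp(M_1(r))-2\rho_1(n_1)\big)\|r\|_2=\|r\|_1\|r\|_2 .\qquad∎$$

We have $\dim I^\sharp(Y_\pm)\le D+\|f\|_E$. This follows from (B1) and (5) if $f$ is not the rational longitude of $E$, and from Theorem 3 if it is. Combine this with (1), Lemmas 5.1 and 5.2, and Bhat's triangle. For every slope $r$ we get
$$s_1(r)s_2(r)+h_1(r)h_2(r)\ \le\ \dim I^\sharp(Y_+)+\dim I^\sharp(Y_-)\ \le\ 2D+2\|r\|_1\|r\|_2. \tag{12}$$

*Proof of Theorem 4.* Evaluate everything at $v$, and write $d_i=\|v\|_i$. By (8), $2d_2\le s_2+h_2$. By Proposition 4.1(a), $e_1\ge2$ and $h_1-d_1\ge2-e_1$. So (12) gives
$$2D\ \ge\ e_1s_2+(h_1-d_1)h_2\ \ge\ 2s_2+(e_1-2)(s_2-h_2)\ \ge\ 2s_2 .\qquad∎$$

## 6. Proof of Theorem 1

We need two more lemmas. The first uses the grading argument of [LY1, Proposition 5.12].

**Lemma 6.1.** *Let a knot manifold be the exterior of a knot in an integer homology sphere $Z$ with $\dim I^\sharp(Z)=1$. If $n\neq0$ is even, then the integer surgeries cannot satisfy $d(n-1)=d(n+1)=d(n)+1$.*

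*Proof.* Reversing orientation if necessary, assume $n>0$, and suppose the equalities hold. By (5), for both $j=0$ and $j=1$ the surgery triangles become short exact sequences
$$0\to I^\sharp(Z)\to I_0(n-1)\to I_j(n)\to0,\qquad 0\to I_j(n)\to I_0(n+1)\to I^\sharp(Z)\to0 .$$
The degrees modulo 4 of these four maps are $(3,0,0,2)$ for $j=0$ and $(1,0,0,0)$ for $j=1$ [LY1, Lemma 5.11]. That computation uses only homology and spin structures, so it applies in any integer homology sphere.

Let $I^\sharp(Z)$ lie in degree $g$. The Poincaré polynomials of $I_0(n+1)$ and $I_0(n-1)$ then differ by $z^g(z^2-z^3)$, and also by $z^g(1-z)$. These are unequal modulo $z^4-1$. ∎

Let $\mathcal N$ denote the twisted $I$-bundle over the Klein bottle.

**Lemma 6.2.** *Let $M$ be a knot manifold with $\kappa\le4$ and $s(\lambda)\le4$.*

- **(a)** *If $s(\lambda)<4$, then $M\cong\mathcal N$.*
- **(b)** *If $\theta>0$, which always holds when $o=1$, then $F$ is a fiber and $s(\lambda)=4$.*
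- **(c)** *If $\|\lambda\|>0$, then $M$ is a once-punctured torus bundle and $\|\lambda\|=2$.*

*Proof.* By (F), the summands $\Gamma_\lambda(\pm\theta/2)$ have dimension $2t$. This gives (b). In case (a) it forces $\theta=0$ and $t=1$. Then $M$ is an orientable annulus bundle over the circle with connected boundary, which is $\mathcal N$.

For (c), apply (4) to triads containing $\lambda$. For $a$ adjacent to $\lambda$, this gives
$$|\dim\Gamma_{a+\lambda}(i)-\dim\Gamma_a(i)|\le\min_\pm\dim\Gamma_\lambda(i\pm o/2).$$
Since $\|a+n\lambda\|\le s(a+n\lambda)$ for all $n$, it follows that
$$\|\lambda\|\le\sum_i\min_\pm\dim\Gamma_\lambda(i\pm o/2).$$
The group $\Gamma_\lambda$ is supported in gradings $\pm\theta/2$. So $\|\lambda\|>0$ forces $\theta=o$ and $\|\lambda\|\le2$. As $\|\lambda\|$ is even, it equals $2$. By (b), $F$ is a fiber. Since $o^2\mid\kappa$, it remains only to exclude $o=2$.

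If $o=2$, then $F$ is a twice-punctured torus and $H_1(M)=\mathbb Z\oplus\mathbb Z/2$, with torsion generated by $\lambda$. The monodromy exchanges the boundary components. Its characteristic polynomial is therefore
$$p(z)=(z+1)(z^2-\ell z+1).$$
Since $|p(1)|=2$, the integer $\ell$ is odd.

Expand $\tau(M)=\sum_i(a_i+b_i[\lambda])z^i$. Up to a unit,
$$\sum_i(a_i+b_i)z^i=\frac{p(z)}{1-z}\equiv1+z+z^2\pmod2 .$$
So three of the numbers $a_i-b_i$ are odd. By (H), $s(\lambda)\ge2\sum|a_i-b_i|\ge6$, a contradiction. ∎

*Proof of Theorem 1.* A toroidal rational homology sphere has an irreducible toroidal summand. By (A) we may therefore assume that $Y$ is irreducible. An incompressible torus splits it into knot manifolds $M_1,M_2$.

Suppose that $D\le4$. Then
$$\kappa_1\kappa_2\,\Delta(\lambda_1,\lambda_2)=|H_1(Y)|\le4 .$$

**Claim.** *A corner $v\ne\lambda_1,\lambda_2$ of either piece is simple for the other.*

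Say $v$ is a corner of $M_1$ and is not simple for $M_2$. Theorem 4 gives $s_2(v)\le4$. By Proposition 4.1(e), $v$ is also a corner of $M_2$, so $s_1(v)\le4$ as well.

Write $d_i=\|v\|_i\ge1$. Then $s_i(v)=d_i+2$, and $h_i(v)\ge d_i$ by Proposition 4.1(a). Now (12) gives $D\ge d_1+d_2+2$. Hence $d_1=d_2=1$ and $D=4$, and equality holds throughout (12). Thus $\dim I^\sharp(Y_\pm)=5$.

So $Z=M_1(v)\#M_2(v)$ is an integer homology sphere with $\dim I^\sharp(Z)=1$. The manifold $Y$ is $n$-surgery on $K_f\subset Z$, and $|n|=|H_1(Y)|$ is nonzero and even. This contradicts Lemma 6.1 and proves the Claim.

**Case 1: some $\|\lambda_i\|_i$ is zero.** Say $\|\lambda_1\|_1=0$. By (12),
$$s_1(\lambda_1)\,s_2(\lambda_1)\le8 .$$
Recall that $s_2(\lambda_1)\ge2$.

*Suppose $o_1=1$.* By Lemma 6.2(b), $M_1$ is fibered and $s_1(\lambda_1)=4$. So $s_2(\lambda_1)=2$. By parity, $\|\lambda_1\|_2=|H_1(M_2(\lambda_1))|=2$. Therefore $o_2=1$, and $\lambda_1$ is simple for $M_2$.

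The manifold $M_1$ has a single gap. By (G) and (8), the slopes adjacent to $\lambda_1$ are not simple for $M_1$. So $M_1$ has no simple slopes. By the Claim, and because $\lambda_1$ is simple for $M_2$, the only corner of $M_2$ is $\lambda_2$. Hence $\|\lambda_2\|_2=0$. The previous paragraph, with the indices exchanged, shows that $\lambda_2$ is simple for $M_1$. This is a contradiction.

*Suppose $o_1=2$.* Then $\kappa_2=\Delta(\lambda_1,\lambda_2)=1$. Put $\mu=\lambda_1$. Since $s_2(\mu)$ is odd, we get $s_2(\mu)=3$ and $s_1(\lambda_1)=2$. So $M_1\cong\mathcal N$.

By (F), the core of the homology sphere $M_2(\mu)$ is fibered. If its genus is $g$, its three generators lie in gradings $0,\pm g$. One of the maps $\partial_\pm$, of degree $\pm1$, is nonzero by (G). So $g=1$.

Apply Lemma 5.2 with $r=\mu$. It gives $\|f\|_E=0$, so changing the gluing by twists along $\mu$ does not change $D$. The map $-1$ on $\partial\mathcal N$ extends over $\mathcal N$. So every union $M_2\cup\mathcal N$ in which the rational longitude of $\mathcal N$ is $\mu$ has framed instanton homology of dimension $D$.

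Orient $(\mu,\lambda_2)$ as a meridian–longitude pair, and put $Z=M_2(\mu-\lambda_2)$. Let $C\subset Z$ be the $(2,1)$-cable of the core. It has genus two. By the description of surgery on cables [Go], $Z_4(C)$ is one of the unions $M_2\cup\mathcal N$ just described, and $Z_3(C)=M_2(3\mu+\lambda_2)$.

Lemma 3.1 applies to the slopes $\infty$ and $3$ of $C$, for which $\theta=3$. With Theorem 3 it gives
$$D=\|3\mu+\lambda_2\|_2+\|\mu-\lambda_2\|_2\ \ge\ 4\|\mu\|_2+2m_2(\mu).$$
If $\|\mu\|_2=1$, then $\mu$ is a corner by Proposition 4.1(e). So $D\ge6$ in every case, a contradiction.

From now on $\|\lambda_i\|_i>0$ for both $i$. Then $M_i$ has a corner other than $\lambda_i$. If $M_i$ has a simple gap $G_i$, Proposition 4.1(c) shows that its endpoints are two distinct corners, both different from $\lambda_i$.

**Case 2: $\lambda_1$ is a corner of $M_2$, and $\lambda_2$ is a corner of $M_1$.** Theorem 4 gives $s_i(\lambda_i)\le4$. By Lemma 6.2, both pieces are once-punctured torus bundles, with $s_i(\lambda_i)=4$ and $\|\lambda_i\|_i=2$.

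Since $\theta_i=1$, Lemma 3.1 shows that every corner of $M_i$ other than $\lambda_i$ is adjacent to $\lambda_i$. By (G), every slope adjacent to $\lambda_i$ has $u_i<2s_i$, and so is not simple for $M_i$.

Inequality (12) at $r=\lambda_1$ gives $4e_2(\lambda_1)\le8$. By Proposition 4.1(d), $\lambda_1$ is an endpoint of a simple gap $G_2$. Both endpoints of $G_2$ are adjacent to $\lambda_2$, and no slope inside $G_2$ is. So the other endpoint is $w=\lambda_1\pm\lambda_2$.

By the Claim, $w$ is simple for $M_1$. But $w$ is adjacent to $\lambda_1$, a contradiction.

**Case 3: after relabelling, $\lambda_1$ is not a corner of $M_2$.** Some corner of $M_2$ differs from both longitudes. By the Claim, $M_1$ has a simple gap $G_1$. Name its endpoints $v,v'$ so that $v\ne\lambda_2$.

By the Claim, $M_2$ has a simple gap $G_2$ containing $v$. Its endpoints $w,w'$ differ from both longitudes, so they lie in $G_1$.

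Let $J_i$ be the closed arc complementary to $G_i$. It contains all corners of $M_i$. The arc $J_1$ meets $G_2$ and misses $w$ and $w'$, so $J_1\subset G_2$. Thus $J_1$ and $J_2$ are disjoint, and we may choose a rational slope $r\in G_1\cap G_2$.

Write $\|\cdot\|_i=k_i\Delta(\cdot,\lambda_i)$ on $G_i$, and form $E$ using $r$. By (A), the slope $f$ is simple for $E$. By Proposition 4.1(c), for slopes $y$ near $f$,
$$\|y\|_E=\frac{k_1k_2}{\kappa_1\kappa_2}\,|H_1(E(y))| .$$
The constant is found by evaluating at $f$. By convexity, the left side is at least the right side for every slope $y$. Taking the slope that gives $Y$, we obtain
$$D\ge k_1k_2\,\Delta(\lambda_1,\lambda_2).$$

Orient all corners and both longitudes to pair positively with $r$. Comparing the two formulas for $\|\cdot\|_i$ near $r$ gives
$$k_i\lambda_i=\sum_a m_i(a)\,a .$$
The arcs $J_1,J_2$ are disjoint and miss $r$. So the products $a\cdot b$, for corners $a$ of $M_1$ and $b$ of $M_2$, are all nonzero and have the same sign. Therefore
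$$D\ \ge\ \sum_{a,b}m_1(a)m_2(b)\,\Delta(a,b)\ \ge\ \Delta(v,w)+\Delta(v,w')+\Delta(v',w)+\Delta(v',w').$$
Each of the last four terms is at least $1$. If all were equal to $1$, then $v-v'$ would pair to zero with both $w$ and $w'$, forcing $v=v'$. So $D\ge5$, the final contradiction. ∎
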